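\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Su}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tensor}{\otimes}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{cora}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
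\newtheorem{example}[theorem]{Example}
\newtheorem*{q1}{Question 1}
\newtheorem*{q2}{Question 2}

\begin{document}

\title{Surgery Complexes and the Satake Compactification of the Moduli of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the stable rational cohomology of the Satake compactification of $\M_g$, that is, of the closure of the Jacobian locus in the Satake compactification of $\A_g$. It is a polynomial algebra. Its generators are indexed by the odd $\kappa$ classes and by modular forms of level one, and cusp forms first contribute in degree $22$. We also construct a spectral sequence of mixed Hodge structures which begins with the compactly supported cohomology of all the $\M_g$ and converges to the span of these generators. Thus nearly all of the cohomology of the moduli spaces of curves cancels between different genera. In particular, tautological classes force the existence of unstable classes of odd degree. The proofs use a complex of surfaces with embedded circles, whose differential either forgets a circle or performs surgery on it.
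\end{abstract}

\maketitle

\section*{Introduction}

The homology of the moduli spaces $\M_{0,n+1}$ forms the gravity operad. Ward \cite{Ward} recovered this operad from a complex of trees, and showed that it acts on the cyclic cohomology of any cyclic operad with a Maurer--Cartan element. He proposed a higher genus analog, in which surfaces are glued with a twist \cite{KSV}, \cite{GK} and the Maurer--Cartan equation becomes the quantum master equation. The latter contains a self-gluing term, which raises the genus. A complex built from it cannot be studied one genus at a time. This suggests a question about the moduli spaces themselves, prior to any action.

\begin{q1} Is there a natural differential connecting the cohomology of the spaces $\M_g$ for different $g$? If so, which classes survive it?
\end{q1}

Answers are known in some neighboring settings.
\begin{itemize}
\item Kontsevich's graph complex computes the weight zero part of $H^*_c(\M_g)$ \cite{CGP}. It has a second differential, which {\bf adds an edge}. Almost all graph cohomology cancels in the resulting spectral sequence \cite{KWZ}.
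\item The {\bf Satake compactification} $\A_g^{Sat}=\A_g\sqcup\dots\sqcup\A_0$ of the moduli space of principally polarized abelian varieties gives a spectral sequence starting from $\bigoplus_g H_c^*(\A_g)$. It converges to the stable cohomology of $\A_g^{Sat}$. Charney and Lee \cite{ChL} showed that this is a polynomial algebra with one generator in degree $2$ and two in each of the degrees $6,10,14,\dots$.
\item In weight zero these two spectral sequences are related by the {\bf tropical Torelli map} \cite{BCGP}.
\end{itemize}

The second example indicates where to look. Let $J_g\subset \A_g^{Sat}$ be the closure of the locus of Jacobians. This projective variety is the Satake compactification of $\M_g$. Its points are the products of Jacobians of total dimension at most $g$. In $J_g$ a nodal curve is identified with its normalization, so curves of different genera lie in one space. We are led to a second question.

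\begin{q2} What is the stable cohomology of $J_g$?
\end{q2}

\subsection*{Summary of Results.}

We answer both questions with rational coefficients. The union $J=\bigcup_gJ_g$ is a commutative monoid under the product of abelian varieties. Let $P^*\subset H^*(J)$ be the space of primitive classes. Let $\mathbb{V}$ be the standard rank two local system on $\M_{1,1}$, and let $s_w$ be the dimension of the space of cusp forms of weight $w$ for $\SL_2(\Z)$.

\begin{thma} The restriction $H^k(J)\to H^k(J_g)$ is an isomorphism for $k\leq 2g$. The ring $H^*(J)$ is the polynomial algebra on $P^*$, and $P^k=0$ unless $k\equiv 2 \bmod 4$. The space $P^2$ has dimension one, and for $j\geq 1$ there is an exact sequence of vector spaces
\begin{equation*}
0\to H^1_c(\M_{1,1};\Sym^{2j}\mathbb{V})\to P^{4j+2}\to \Q\cdot\kappa_{2j+1}\to 0.
\end{equation*}
The map to $\Q\cdot\kappa_{2j+1}$ is restriction to $\M_g$ for large $g$. In particular $\dim P^{4j+2}=2+2s_{2j+2}$.
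\end{thma}

So $J_g$ and $\A_g^{Sat}$ have the same stable Betti numbers in degrees below $22$. In degree $22$ the Jacobian locus has two further classes, which are due to the cusp form of weight $12$.

The passage from $H^*(J)$ to $P^*$ removes the products of Jacobians and leaves one copy of each $\M_g$. This answers Question 1. Here and below $\M_1$ means $\M_{1,1}$.

\begin{thmb} There is a spectral sequence of mixed Hodge structures
\begin{equation*}
E_1=\bigoplus_{g\geq 1}H_c^*(\M_g)\ \Longrightarrow\ P^*,
\end{equation*}
in which $d_r$ raises the cohomological degree by $1$ and the genus by $r$. Only the genera $g\leq k/2$ contribute in degree $k$. Every class of degree $k\not\equiv 2\bmod 4$ cancels, and exactly $2+2s_{2j+2}$ dimensions survive in degree $4j+2\geq 6$.
\end{thmb}

The theorem constrains the unstable cohomology of $\M_g$ in all weights. It produces unknown classes from known ones, as in the following consequence.

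\begin{cora} Let $g\geq 2$ and $i\not\equiv 2g \bmod 4$, and suppose that $H^i(\M_g)$ contains a nonzero class of weight $i$, for example a tautological class. Then $\gr^W_{i+6r}H^{i+6r-1}(\M_{g+r})\neq 0$ for some $r\geq 1$.
\end{cora}

For $g=3$ and $i=0$, Tommasi's class in $H^5(\M_4)$ \cite{To} has the predicted degree and weight. The corollary gives infinitely many odd classes of this kind.

Both theorems rest on a topological calculation. We define a \emph{surgery complex} $\K$, generated by families of closed connected surfaces with disjoint embedded circles. Its differential forgets a circle or performs surgery on it. The circles are not parametrized, so the pieces are glued with a twist, as in the gravity operad.

\begin{thmc} The homology of $\K$ has dimension one in each of the degrees $2,6,10,\dots$ and vanishes otherwise. These classes are dual to $\kappa_1,\kappa_3,\kappa_5,\dots$.
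\end{thmc}

We filter $\K$ by genus. The genus zero part is acyclic, and the genus $g$ part computes the dual of $H^*_c(\M_g)$ when $g\geq 2$. Genus one is different, because a torus has translations and its Jacobian does not record them. This difference is the source of the modular forms in Theorem A.

\subsection*{Connections with the literature.}

Theorem A is the counterpart for curves of the theorem of Charney and Lee \cite{ChL}, which was refined by Chen and Looijenga \cite{CL}. Charney and Lee also studied the period map on stable curves by homotopical methods \cite{ChL2}. We know of no earlier calculation of the stable cohomology of $J_g$.

The spectral sequence of Khoroshkin, Willwacher and \v{Z}ivkovi\'c \cite{KWZ} is the model for Theorem B, and \cite{BCGP} gives a related construction in weight zero. Theorem B concerns all weights. Ribbon graph complexes with a genus raising differential appear in work of Merkulov and Willwacher \cite{MeW}, and Merkulov \cite{Me} extended the gravity operad to all genera. Steinebrunner \cite{St} relates the surface cobordism category to tropical moduli spaces.

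The proof of Theorem C uses Harer stability and the theorem of Madsen and Weiss \cite{MW}. It also borrows their strategy of forming a homotopy colimit over surgeries and making the surfaces connected by adding tubes. The use of cell attachments and indecomposables follows Galatius, Kupers and Randal-Williams \cite{GKRW}. The removal of trivial circles in Section \ref{sec:genus} is the familiar removal of univalent and bivalent vertices from a graph complex, as in \cite{DW} and \cite[\S4.3]{Ward}.

\subsection*{Future Directions} The following matters are not settled here.

{\bf The Hodge structure of the generators.} We expect the first map in Theorem A to respect mixed Hodge structures. We construct it only as a linear map. See Example \ref{ex:11} for evidence.

{\bf Actions.} We do not construct the action on modular operads that is asked for in \cite{Ward}. One could try to realize $\K$ as a complex of arity zero operations on solutions of the quantum master equation.

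{\bf The length of the differentials.} A formula for the number $r$ in the corollary would locate the new classes in a specific genus.

\subsection*{Outline} Section \ref{sec:monoid} constructs the spectral sequence of Theorem B. Section \ref{sec:surgery} defines the surgery complex and maps it to the Jacobian locus. Theorem C is proved in Section \ref{sec:homology}. In Section \ref{sec:genus} we study the genus filtration and finish the proofs of Theorems A and B. Consequences and comparisons with known calculations are given in Section \ref{sec:examples}. The results that we quote are stated in Appendix \ref{sec:app} as (A1)--(A6).

\section{Commutative monoids and the Jacobian locus}\label{sec:monoid}

Homology and cohomology have rational coefficients. A \emph{monoid} is an $E_\infty$-space, and pushouts of monoids are homotopy pushouts. For a map of chain complexes $C'\to C$ we write $C/C'$ for the cone. Surfaces and diffeomorphisms are oriented.

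\subsection{Linearization}

\begin{definition} For a monoid $M$, let $\LL(M)$ be the rationalization of the connective spectrum associated to the group completion $M^{gp}$. We regard it as a chain complex, with homology $\pi_*(M^{gp})\tensor\Q$.
\end{definition}

We use the following standard properties. The functor $\LL$ preserves homotopy colimits. It takes the free monoid $F(Y)=\coprod_r(Y^r)_{hS_r}$ to $C_*(Y)$. By the group completion theorem \cite{McS} we have $H_*(M^{gp})=H_*(M)[\pi_0^{-1}]$. If $M^{gp}$ is connected, then this ring is free graded commutative, and $H_*(\LL M)$ is its space of indecomposables. A map of monoids which is an isomorphism on homology induces an equivalence on $\LL$.

Given a pair $(Y,Y')$ and a map $Y'\to M$, let $M\cup Y$ be the pushout of $M\leftarrow F(Y')\to F(Y)$. We call this a \emph{cell attachment}. Then
\begin{equation}\label{eq:cell}
\LL(M\cup Y)/\LL(M)\simeq C_*(Y,Y').
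\end{equation}
The space $M\cup Y$ is filtered by the number of factors from $Y$, and the $r$th quotient is
\begin{equation}\label{eq:quot}
M_+\wedge\big((Y/Y')^{\wedge r}\big)_{hS_r}.
\end{equation}
We will recognize cell attachments by exhibiting a filtration with these quotients.

\subsection{The Jacobian monoid} Give $J=\bigcup J_g$ the colimit topology. By (A1) it is a connected commutative monoid. As a set it is the free commutative monoid on $\coprod_{g\geq1}\M_g$. Let $J^{(g)}\subset J$ be the submonoid of products in which every factor has genus at most $g$. Thus $J^{(0)}$ is a point. The period map takes the pair $(\Mb_g,\partial\Mb_g)$ to $(J^{(g)},J^{(g-1)})$.

\begin{proposition}\label{prop:Jcells} For $g\geq 1$ the period map induces an equivalence
\begin{equation*}
C_*(\Mb_g,\partial\Mb_g)\simeq \LL(J^{(g)})/\LL(J^{(g-1)}).
\end{equation*}
\end{proposition}
\begin{proof} Let $F_r\subset J^{(g)}$ consist of the products with at most $r$ factors of genus $g$. Its intersection with any $J_G$ is a finite union of images of products of spaces $\Mb_h$. It is therefore a closed subvariety, and the inclusions between these subvarieties are cofibrations. Put $\M_g^+=\Mb_g/\partial\Mb_g$. Multiplication gives a map
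\begin{equation*}
(J^{(g-1)}\cap J_G)_+\wedge(\M_g^+)^{\wedge r}/S_r\longrightarrow (F_r\cap J_{G+rg})/(F_{r-1}\cap J_{G+rg}).
\end{equation*}
By (A1) this is a continuous bijection of compact Hausdorff spaces, and so a homeomorphism. Orbits and homotopy orbits of $S_r$ have the same rational homology. Letting $G\to\infty$ and comparing with \eqref{eq:quot}, we see that $J^{(g-1)}\cup\Mb_g\to J^{(g)}$ is an isomorphism on homology. Now apply \eqref{eq:cell}.
\end{proof}

\begin{proposition}\label{prop:stab} The restriction $H^k(J)\to H^k(J_g)$ is an isomorphism for $k\leq 2g$.
\end{proposition}
\begin{proof} The space $J_{g+1}\setminus J_g$ is stratified by finite quotients of products $\prod\M_{g_i}$ with $\sum g_i=g+1$. By (A3) these have no compactly supported cohomology below degree $2g+2$. Hence $H^k(J_{g+1},J_g)=0$ for $k\leq 2g+1$. Apply this to $g,g+1,\dots$.
\end{proof}

\begin{corollary}\label{cor:ss} There is a spectral sequence of mixed Hodge structures with $E_1=\bigoplus_{g\geq1}H_c^*(\M_g)$ which converges to $P^*$. The differential $d_r$ raises the degree by $1$ and the genus by $r$.
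\end{corollary}
\begin{proof} Filter $\LL(J)$ by the $\LL(J^{(g)})$, apply Proposition \ref{prop:Jcells}, and dualize. The dual of $H_*(\LL J)$ is $P^*$. By (A3) only $g\leq k/2$ contributes in degree $k$, so the spectral sequence converges.

Each $J^{(g)}$ is an increasing union of projective varieties, and its product and the period maps are algebraic. By (A6), $C_*(J^{(g)})$ is therefore an augmented commutative algebra in the derived category of ind-mixed Hodge structures. Its derived indecomposables lift $\LL(J^{(g)})$. The maps of Proposition \ref{prop:Jcells} lift as well, and they remain equivalences because forgetting the Hodge structure is conservative.
\end{proof}

It remains to compute $H_*(\LL J)$.

\section{The surgery complex}\label{sec:surgery}

\subsection{Surfaces with circles} A \emph{circle system} on a closed surface $\Sigma$ is a finite set $\sigma$ of disjoint embedded circles. The surface may be empty or disconnected. The circles are neither oriented nor parametrized, and they may be parallel or bound discs. The components of $\Sigma\setminus\sigma$ are called \emph{pieces}.

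We equip each circle with the germ of a collar $S^1\times(-\epsilon,\epsilon)\to\Sigma$, taken up to the action of $O(2)$ in which reflections reverse both factors. We also give $\Sigma$ a complex structure which is standard on these germs. The space of such choices is contractible. Let $S_n^{\circ}$ be the classifying space of these data with $n$ numbered circles, that is, the realization of the simplicial groupoid of smooth families over simplices. Then
\begin{equation*}
S^\circ_n\simeq\coprod_{(\Sigma,\sigma)}B\Diff(\Sigma;\sigma_1,\dots,\sigma_n).
\end{equation*}
For $1\leq i\leq n$ there are two maps $S^\circ_n\to S^\circ_{n-1}$. The map $f_i$ \emph{forgets} $\sigma_i$. The map $s_i$ performs \emph{surgery}: it cuts along $\sigma_i$ and uses the collar to attach two unit discs. Operations on different circles commute up to canonical isomorphism, and they are compatible with renumbering and with disjoint union.

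\begin{definition} The \emph{surgery monoid} $\Su$ is the realization of this symmetric semi-cubical space. It is glued from the spaces $(S^\circ_n\times[0,\infty]^n)_{hS_n}$, where the face $t_i=0$ is attached by $f_i$ and the face $t_i=\infty$ by $s_i$. We call $t_i$ the \emph{weight} of $\sigma_i$. The product is disjoint union. The \emph{surgery complex} is $\K=\LL(\Su)$.
\end{definition}

\subsection{Cells} A \emph{type} is a diffeomorphism class of pairs $(\Sigma,\sigma)$ with $\Sigma$ connected and nonempty. A set $\T$ of types is \emph{closed} if it contains the components of all faces of its members. In that case let $\Su(\T)$ be the submonoid of surfaces whose components all lie in $\T$, and put $\K(\T)=\LL(\Su(\T))$. We write $\sgn$ for the sign of the permutation that a diffeomorphism induces on $\sigma$.

\begin{lemma}\label{lem:cells} Let $\T\subset\T'$ be closed. There is a spectral sequence converging to the homology of $\K(\T')/\K(\T)$, with
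\begin{equation*}
E^1_{n,*}=\bigoplus_{\substack{(\Sigma,\sigma)\in\T'\setminus\T\\ |\sigma|=n}}H_*(B\Diff(\Sigma,\sigma);\sgn),\qquad d^1=\sum_{i=1}^n(-1)^{i-1}(f_i-\bar s_i).
\end{equation*}
Here $\bar s_i=s_i$ if $\sigma_i$ does not separate. If $\sigma_i$ separates, then $\bar s_i$ is $s_i$ followed by the projection to the component which contains all the remaining circles. This is zero if there is no such component, and is the sum of both projections if $n=1$. Terms of type in $\T$ are omitted.
\end{lemma}
\begin{proof} Let $\T_n$ consist of $\T$ and the types in $\T'$ with at most $n$ circles. This set is closed. Let $Y$ be the part of $(S^\circ_n\times[0,\infty]^n)_{hS_n}$ with type in $\T_n\setminus\T_{n-1}$, and let $Y'$ be its boundary. Filter $\Su(\T_n)$ by the number of components with type in $\T_n\setminus\T_{n-1}$. A surface is uniquely a disjoint union of connected ones, so the quotients are those of \eqref{eq:quot}. Hence $\Su(\T_n)\simeq\Su(\T_{n-1})\cup Y$, and \eqref{eq:cell} gives $E^1$.

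The functor $\LL$ turns disjoint unions into sums. So on the face $t_i=\infty$ of a separating circle, the attaching map is the sum of two maps, one for each component. Such a map lands in $\K(\T_{n-2})$ unless its component carries all $n-1$ remaining circles. This gives $d^1$.
\end{proof}

Let $\Su^{(g)}$ and $\K^{(g)}$ correspond to the closed set of types of genus at most $g$. Put $\gr_g\K=\K^{(g)}/\K^{(g-1)}$, with $\K^{(-1)}=0$.

\subsection{Grafting} Given a surface with weighted circles, cut along each $\sigma_i$ and insert the flat cylinder $S^1\times[0,t_i]$. This is plumbing with parameter $e^{-t_i}$. If $t_i=\infty$, we insert two unit discs which meet in a node. The result is a nodal curve that depends continuously on all the data. Take the Jacobian of its normalization. By (A1) this is a continuous function to $J$.

At $t_i=0$ nothing is inserted. At $t_i=\infty$ normalization removes the new node and leaves the result of surgery. Disjoint unions go to products. We thus obtain a map of monoids $\Su\to J$, which takes $\Su^{(g)}$ to $J^{(g)}$. It induces a filtered map
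\begin{equation}\label{eq:compare}
\K\longrightarrow\LL(J).
\end{equation}

\section{The homology of the surgery complex}\label{sec:homology}

Write $\Su=\{\emptyset\}\sqcup\Su'$, where $\Su'$ is the subspace of nonempty surfaces. We compute the homology of $\Su'$ by reducing to a single piece of large genus.

\subsection{Adding tubes}

\begin{lemma}\label{lem:room} Let $Z$ be a nonempty manifold with an open, symmetric, irreflexive relation called disjointness. Suppose that for each finite subset of $Z$ some element is disjoint from all of its members. Let $Z_n$ be the space of pairwise disjoint $n$-tuples, with $Z_0$ a point. Then the complex
\begin{equation*}
\bigoplus_{n\geq0}C_*(Z_n)\tensor_{S_n}\sgn\,[n]
\end{equation*}
is acyclic. Its differential is the sum of the internal one and the alternating sum of the forgetful maps.
\end{lemma}
\begin{proof} Before taking coinvariants, this is the augmented chain complex of a semi-simplicial space which is weakly contractible by (A5). The operators $\frac{1}{n!}\sum_{\tau\in S_n}\sgn(\tau)\tau$ commute with the differential. So the coinvariants form a direct summand.
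\end{proof}

By the Serre spectral sequence the same conclusion holds for a bundle of such spaces $Z$ over any base.

A \emph{tube} on a surface is an unordered pair of distinct points, together with an orientation reversing isometry between their circles of tangent directions. Two tubes are disjoint if their points are. Tubes satisfy the hypotheses of Lemma \ref{lem:room}, also when their ends are required to lie in given nonempty open sets.

Surgery on a circle leaves behind a tube, at the centers of the two new discs. Conversely, the circle can be restored from the tube, up to a contractible choice. Thus surgery on a chosen set of circles identifies our classifying spaces, up to equivalence, with those of surfaces carrying tubes in place of these circles. Under this identification the corresponding maps $s_i$ forget a tube.

Let $X\subset\Su'$ be the subspace of surfaces with exactly one piece. Let $X^{\geq h}\subset X$ be the subspace where this piece has genus at least $h$. These are unions of cells closed under faces: in $X$, surgery preserves the genus of the piece, and forgetting a circle raises it by one.

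\begin{proposition}\label{prop:reduce} For every $h$, the inclusions $X^{\geq h}\subset X\subset\Su'$ are isomorphisms on homology.
\end{proposition}
\begin{proof} Filter $\Su'$ by the number of pieces. Surgery preserves this number. Forgetting a circle preserves it if the same piece lies on both sides, and lowers it otherwise. We claim that the $k$th quotient is acyclic for $k\geq2$.

Since we work rationally, we may number the pieces. Filter again, by the number of circles which do \emph{not} join piece $1$ to piece $2$. In the associated graded, the only remaining faces are the surgeries on circles that join these two pieces. Performing all of these surgeries gives a surface with numbered pieces, together with disjoint tubes from piece $1$ to piece $2$. The associated graded is therefore a bundle of the complexes of Lemma \ref{lem:room}, and is acyclic. This proves the claim, and so $H_*(X)\cong H_*(\Su')$.

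In $X^{\geq h}/X^{\geq h+1}$ the only remaining faces are again the surgeries. Performing all of them gives a closed surface $\Sigma_h$ of genus $h$ with disjoint tubes. So this quotient is a bundle over $B\Diff(\Sigma_h)$ of the complexes of Lemma \ref{lem:room}, and is acyclic.
\end{proof}

\subsection{The stable calculation} Make $\Q[\kappa_1,\kappa_2,\dots]$ a Hopf algebra with the $\kappa_a$ primitive, and let $R$ be its graded dual. This is a polynomial algebra with one generator in each positive even degree. By (A2) it is the stable homology of $B\Diff(\Sigma_h)$. Its product is induced by the connected sum of bundles with trivialized discs.

Let $U$ be the graded dual of $H^*(BO(2))=\Q[p]$, where $|p|=4$. It has a basis $u_0,u_1,\dots$ with $|u_j|=4j$. Let $\varepsilon\colon U\to\Q$ be the projection to degree zero. Let $\varphi\colon U\to R$ be dual to the ring map
\begin{equation*}
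\kappa_{2j}\mapsto 2p^j\quad(j\geq1),\qquad \kappa_{2j+1}\mapsto0\quad(j\geq0).
\end{equation*}
Then $\varphi(u_0)=1$. For $j\geq1$ the element $\varphi(u_j)$ pairs nontrivially with the primitive class $\kappa_{2j}$. So it can be taken as the polynomial generator of $R$ in degree $4j$.

\begin{proposition}\label{prop:stable} The inclusion of closed surfaces of large genus induces an isomorphism
\begin{equation*}
R/(\varphi(u_1),\varphi(u_2),\dots)\cong H_*(\Su').
\end{equation*}
\end{proposition}
\begin{proof} Fix $N$, and take $h_0$ so large that (A2) applies in degrees up to $N+2$ for all $h\geq h_0$. By Proposition \ref{prop:reduce} it suffices to compute $H_q(X^{\geq h_0})$ for $q\leq N$.

Let $X_{h,n}\subset S^\circ_n$ classify the surfaces with one piece, of genus $h$. After orienting the circles and replacing them by tubes, it becomes a bundle of $n$-tori over the moduli stack $\M_{h,2n}$. The Euler classes of this bundle are, up to sign, the sums $\psi_{2i-1}+\psi_{2i}$. They form a regular sequence in the stable cohomology. Reversing the $i$th circle exchanges $\psi_{2i-1}$ and $\psi_{2i}=-\psi_{2i-1}$. So in degrees up to $N$ we have
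\begin{equation}\label{eq:Xhn}
H^*(X_{h,n})=\Q[\kappa_1,\kappa_2,\dots]\tensor\Q[p_1,\dots,p_n],
\end{equation}
where $p_i$ is the square of the Euler class $\psi$ of the $i$th circle.

The vertical tangent bundle is trivialized along an oriented circle, so the fiber integrals defining the $\kappa_a$ are additive under cutting. The two discs added by a surgery form a sphere bundle with structure group $SO(2)$, whose class $\kappa_a$ is $\psi^a+(-\psi)^a$. Hence surgery on $\sigma_i$ adds $2p_i^j$ to $\kappa_{2j}$ and does not change $\kappa_{2j+1}$. In particular, we may take the $\kappa_a$ in \eqref{eq:Xhn} to be those of the surface before any surgery.

With this choice $H_*(X_{h,n})=R\tensor U^{\tensor n}$ in our range. The map $f_i$ applies $\varepsilon$ to the $i$th factor of $U$ and raises $h$ by one. The map $s_i$ applies $\varphi$ to that factor, multiplies the result into $R$, and preserves $h$. Record $h$ by a power of a variable $x$. The spectral sequence for the filtration of $X^{\geq h_0}$ by the number of circles then has, in the rows $q\leq N$,
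\begin{equation*}
E^1_{n,*}=x^{h_0}\Q[x]\tensor R\tensor\Lambda^nU,\qquad d^1(u)=x\,\varepsilon(u)-\varphi(u).
\end{equation*}
This is the Koszul complex of the regular sequence $x-1,\ -\varphi(u_1),\ -\varphi(u_2),\dots$. So these rows of $E^2$ are concentrated in the column $n=0$, where they give the stated quotient. The claim follows in degrees up to $N$, and $N$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem C] By Proposition \ref{prop:stable} and (A2), every class in $H_*(\Su')$ comes from a bundle of connected surfaces with a trivialized disc. Given two such bundles, form their connected sum and let the weight of the connecting circle run from $0$ to $\infty$. This is a homotopy from the connected sum to the disjoint union. It follows that the isomorphism of Proposition \ref{prop:stable} is multiplicative. Taking the second bundle to be a fixed sphere shows that the class $e=[S^2]\in H_0(\Su')$ acts as the identity on $H_*(\Su')$.

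Now $\pi_0(\Su)=\{1,e\}$ with $e^2=e$. Therefore $\Su^{gp}$ is connected, and
\begin{equation*}
H_*(\Su^{gp})=H_*(\Su)[e^{-1}]=H_*(\Su')=R/(\varphi(u_1),\varphi(u_2),\dots).
\end{equation*}
The indecomposables of this ring are $H_*(\K)$. They are dual to the span of $\kappa_1,\kappa_3,\dots$.
\end{proof}

\section{The genus filtration}\label{sec:genus}

\subsection{Antennas} Let $(\Sigma,\sigma)$ be a type. Call it a \emph{path} if $\Sigma$ is a sphere and the dual tree of $\sigma$ is linear. We include the sphere with no circles. Call it \emph{essential} if $\Sigma$ has positive genus and no circle bounds a disc.

Suppose $(\Sigma,\sigma)$ is not a path. An \emph{antenna} is a maximal sequence of circles $c_1,\dots,c_j$, bounding nested discs $D_1\supset\dots\supset D_j$, such that the circles which meet $D_i$ are exactly $c_i,\dots,c_j$. We call $c_j$ its \emph{tip}. Distinct antennas are disjoint. A type which is neither a path nor essential has at least one antenna.

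The \emph{core} of $\sigma$ is obtained by shortening each antenna to one circle. Let $N(\sigma)$ be the number of circles in the core. Deleting a circle from an antenna of length at least two leaves the core unchanged. Deleting any other circle lowers $N$, or else produces a path.

\begin{lemma}\label{lem:antenna} For $g\geq1$ let $\T_g$ consist of the types of genus less than $g$ and the essential types of genus $g$. Let $\T_0$ consist of the paths. Then $\K(\T_g)\to\K^{(g)}$ is an equivalence for all $g\geq 0$.
\end{lemma}
\begin{proof} A genus $g$ component of a face of a genus $g$ type is obtained, up to diffeomorphism, by deleting circles. So $\T_g$ is closed, and so is the set obtained by adjoining to $\T_g$ all other genus $g$ types with $N\leq m$. It suffices to show that the quotient of two consecutive stages is acyclic. We apply Lemma \ref{lem:cells} to this quotient.

The only terms of $d^1$ which stay in genus $g$ and preserve $N$ are the following. We may forget any circle in an antenna of length at least two. We may also perform surgery on the tip of such an antenna and discard the resulting sphere. In particular the core is preserved, so fix a core and number its circles. This is harmless, since taking coinvariants for a finite group is exact.

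The space of ways to lengthen an antenna by a given number of circles is contractible. So the homology of the classifying space does not depend on the lengths of the antennas, and each of the above faces induces the identity on it. Thus $(E^1,d^1)$ is the tensor product of this homology with one complex for each antenna. That complex has a generator $e_j$ for each length $j\geq1$, and for $j\geq2$ its differential is
\begin{equation*}
d^1e_j=\Big(\sum_{i=1}^j(-1)^{i-1}-(-1)^{j-1}\Big)e_{j-1}=
\begin{cases}e_{j-1}& j\text{ even},\\ 0& j\text{ odd}.\end{cases}
\end{equation*}
It is acyclic. There is at least one antenna, so $E^2=0$.
\end{proof}

\begin{proposition}\label{prop:zero} The complex $\K^{(0)}$ is acyclic.
\end{proposition}
\begin{proof} By Lemma \ref{lem:antenna} we need only consider paths. For a path with $n\geq1$ circles the classifying space is $BO(2)$. A reflection acts on $H_{2i}(BSO(2))$ by $(-1)^i$, and it reverses the order of the circles. So $E^1_{n,2i}$ is $\Q$ if $i+n(n-1)/2$ is even, and is zero otherwise. For $n=0$ the classifying space is $BSO(3)$, and the same description holds.

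Let $n$ be odd. Then $E^1_{n,*}$ and $E^1_{n-1,*}$ occupy the same degrees, and each relevant face induces the standard isomorphism between them. The forgetful faces have total coefficient $1$. The surgeries at the two ends have total coefficient $2$; when $n=1$ these two terms are the two projections. Hence $d^1\colon E^1_{n,*}\to E^1_{n-1,*}$ is an isomorphism for every odd $n$, and $E^2=0$.
\end{proof}

\subsection{Essential circles} Let $\mathbb{T}_g$ be Teichm\"uller space, and let $\mathbb{T}_g^{thin}=\bigcup_c\mathbb{T}_c$ be its thin part as in (A4).

\begin{proposition}\label{prop:thin} For $g\geq1$ there is an equivalence
\begin{equation*}
\gr_g\K\simeq C_*\big((\mathbb{T}_g,\mathbb{T}_g^{thin})_{h\Diff(\Sigma_g)}\big).
\end{equation*}
Under it, the map to $C_*(\Mb_g,\partial\Mb_g)$ induced by \eqref{eq:compare} is the projection from homotopy orbits to orbits. This map is an equivalence for $g\geq2$.
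\end{proposition}
\begin{proof} Fix a surface $\Sigma_g$. Let $Y$ be the space of essential circle systems on it, with collars, complex structure and weights in $[0,\infty]$, where circles of weight $0$ are forgotten. Let $Y_\infty$ be the subspace where some weight is $\infty$. Surgery on an essential circle produces only components of smaller genus. So $(Y,Y_\infty)_{h\Diff(\Sigma_g)}$ maps to $(\Su(\T_g),\Su^{(g-1)})$. Filtering by the number of circles and using Lemmas \ref{lem:cells} and \ref{lem:antenna}, we see that the chains on this pair are equivalent to $\gr_g\K$. The map to $(J^{(g)},J^{(g-1)})$ factors through $(\Mb_g,\partial\Mb_g)$, by grafting and stabilizing.

Fix a large number $T$, and let $Y_{>T}$ be the subspace where some weight exceeds $T$. It deformation retracts onto $Y_\infty$. By excision we may replace $(Y,Y_\infty)$ by $(Y\setminus Y_\infty,\,Y_{>T}\setminus Y_\infty)$. The first space is contractible, as one sees by scaling all weights to zero. The second is covered by open sets $Y_c$, where $c$ is an isotopy class of essential circles and $Y_c$ is the set where some circle in the class $c$ has weight greater than $T$.

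A finite intersection of the $Y_c$ is empty unless the classes have disjoint representatives. We claim that in this case it is acyclic. Scale the weights of the circles in all other classes to zero, and normalize the weights within each of the given classes. What remains is the space of systems with at least one circle in each given class, where the weights in each class lie in a simplex.

If $g\geq2$, the space of systems with given multiplicities is contractible by (A4), and the circles in each class are linearly ordered once we choose a side. So we obtain a product of copies of the contractible semi-simplicial set with one simplex in each dimension. If $g=1$ there is only one class, and systems of $n$ circles are equivalent to configurations of $n$ points in $S^1$. Then the claim follows from Lemma \ref{lem:room} with $Z=S^1$.

Grafting gives an equivariant map $Y\setminus Y_\infty\to\mathbb{T}_g$. A curve at the core of a long cylinder is short. So for large $T$ this map takes $Y_c$ into $\mathbb{T}_c$. By (A4) the two covers have the same nerve, and all their nonempty finite intersections are acyclic. Hence
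\begin{equation*}
(Y\setminus Y_\infty,\,Y_{>T}\setminus Y_\infty)\to(\mathbb{T}_g,\mathbb{T}_g^{thin})
\end{equation*}
is an isomorphism on homology. By (A4) the relative homology of the orbit spaces is $H_*(\Mb_g,\partial\Mb_g)$, and the first two assertions follow.

For $g\geq2$ the group $\Diff(\Sigma_g)$ has contractible components, and the mapping class group acts properly on $\mathbb{T}_g$. So orbits and homotopy orbits have the same rational homology.
\end{proof}

For $j\geq1$, let $W_j$ be the dual of $H^1_c(\M_{1,1};\Sym^{2j}\mathbb{V})$.

\begin{proposition}\label{prop:one} The homology of $\gr_1\K$ is $\Q$ in degree $2$ and $W_j$ in degree $4j+1$ for $j\geq1$, and is otherwise zero. The map to $H_*(\Mb_1,\partial\Mb_1)$ is an isomorphism in degree $2$.
\end{proposition}
\begin{proof} We have $\Diff(T^2)\simeq T^2\rtimes\SL_2(\Z)$, and the cohomology of $BT^2$ is $\Sym^k\mathbb{V}$ in degree $2k$. Proposition \ref{prop:thin} therefore gives a spectral sequence
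\begin{equation*}
H^a_c(\M_{1,1};\Sym^k\mathbb{V})\Longrightarrow H^{a+2k}(\gr_1\K).
\end{equation*}
By (A3) its nonzero terms are a copy of $\Q$ at $(a,k)=(2,0)$ and the groups at $(a,k)=(1,2j)$ with $j\geq1$. No two of these lie in adjacent total degrees, so the spectral sequence degenerates. The row $k=0$ is the image of $H^*(\Mb_1,\partial\Mb_1)$, which is concentrated in degree $2$.
\end{proof}

\subsection{Completing the calculation}

\begin{proof}[Proof of Theorems A and B] Let $C$ be the cone of the filtered map $\K\to\LL(J)$. By Propositions \ref{prop:Jcells}, \ref{prop:zero} and \ref{prop:thin}, the graded pieces $\gr_gC$ are acyclic for $g\neq1$. By Proposition \ref{prop:one}, the homology of $C$ is therefore $W_j$ in degree $4j+2$ for $j\geq1$, and is otherwise zero. By Theorem C the homology of $\K$ also lies in even degrees. So the long exact sequence of the cone breaks into short exact sequences
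\begin{equation*}
0\to H_k(\K)\to H_k(\LL J)\to H_k(C)\to0.
\end{equation*}
Dualizing gives the description of $P^*$ in Theorem A, and (A3) gives its dimension. The identification of the map to $\Q\cdot\kappa_{2j+1}$ follows from Proposition \ref{prop:stable}, because on surfaces with no circles $\Su\to J$ is the period map.

The ring $H_*(J)$ is free commutative on $H_*(\LL J)$, which is even and of finite type. So the dual Hopf algebra $H^*(J)$ is polynomial on $P^*$. The stable range is Proposition \ref{prop:stab}. This proves Theorem A, and Theorem B follows from Corollary \ref{cor:ss}.
\end{proof}

\section{Examples}\label{sec:examples}

We first record two general consequences of Theorem B. The first is immediate.

\begin{corollary} Let $b_k=\sum_{g\geq1}\dim H^k_c(\M_g)$. There is a power series $B(t)$ with nonnegative integer coefficients such that
\begin{equation*}
\sum_kb_kt^k=t^2+\sum_{j\geq1}(2+2s_{2j+2})\,t^{4j+2}+(1+t)B(t).
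\end{equation*}
\end{corollary}

\begin{corollary}\label{cor:odd} If $k\not\equiv2\bmod4$, then for every $G$ we have
\begin{equation*}
\sum_{g>G}\dim\gr^W_kH_c^{k+1}(\M_g)\ \geq\ \sum_{g\geq G}\dim\gr^W_kH^k_c(\M_g).
\end{equation*}
\end{corollary}
\begin{proof} The weights of $H_c^{k-1}$ are at most $k-1$. So no class of weight $k$ and degree $k$ is the target of a differential. Since $P^k=0$, every such class supports a differential, and its target has weight $k$ and larger genus.
\end{proof}

Setting $k=6g-6-i$ and applying Poincar\'e duality gives the corollary in the introduction.

\begin{example}{\bf Stable classes.} Let $k\geq 48$ be divisible by $4$, and take $g=1+\lfloor3k/16\rfloor$. Then $i=6g-6-k$ lies in the stable range of (A2), and $i/2>k/16-3$. So the left side of Corollary \ref{cor:odd}, for this value of $G=g$, is at least the number of partitions of $\lfloor k/16\rfloor-3$. The classes obtained in this way are dual to classes of odd degree, whose weight exceeds their degree by exactly one.
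\end{example}

\begin{example}{\bf Low degrees.} The cohomology of $\M_g$ is known for $g\leq4$ \cite{Lo93}, \cite{To}. The nonzero groups $H_c^k(\M_g)$ have dimension one and occur in the following degrees.
\begin{center}
\begin{tabular}{c|cccc}
$g$ & $1$ & $2$ & $3$ & $4$\\ \hline
$k$ & $2$ & $6$ & $6,\,10,\,12$ & $13,\,14,\,16,\,18$
\end{tabular}
\end{center}
Only these genera contribute in degrees $k\leq9$. There we find one class in degree $2$ and two in degree $6$, as Theorem B requires. Likewise $J_3=\A_3^{Sat}$, and Theorem A gives $\dim H^6(J_3)=3$, in agreement with Hain \cite{Ha}.

In degree $10$ two classes must survive, and the table contains only one. Hence $H_c^{10}(\M_5)\neq0$, which agrees with the five-spoke wheel class of \cite{CGP}. The class in $H_c^{12}(\M_3)$ must cancel against a class of degree $13$ and weight $12$, and $H_c^{13}(\M_4)$ has this weight. Finally, the class in $H^{16}_c(\M_4)$ shows that $\gr^W_{16}H_c^{17}(\M_g)\neq0$ for some $5\leq g\leq8$.
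\end{example}

\begin{example}\label{ex:11}{\bf The first cusp form.} We have $\dim P^{22}=4$. Comparing with \cite{ChL}, the restriction $H^{22}(\A_g^{Sat})\to H^{22}(J_g)$ is not surjective for large $g$. Payne and Willwacher \cite{PW} found the Hodge structure of the weight $12$ cusp form in $H_c^{22}(\M_9)$ by a graph calculation. This is the degree in which Theorem A places that cusp form.
\end{example}

\appendix
\section{Recollection of the results used}\label{sec:app}

\subsection*{(A1) Jacobians} The period map extends to a morphism $\Mb_g\to\A_g^{Sat}$, which sends a stable curve to the Jacobian of its normalization \cite{Na}. Its image $J_g$ consists of the products of Jacobians of total dimension at most $g$ \cite{Ho}. The inclusions $\A_g^{Sat}\subset\A^{Sat}_{g+1}$ and the product maps $\A_g^{Sat}\times\A_h^{Sat}\to\A_{g+h}^{Sat}$ are morphisms of projective varieties. A principally polarized abelian variety is uniquely a product of indecomposable ones. The Jacobian of a smooth connected curve of positive genus is indecomposable and determines the curve, by Torelli's theorem.

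\subsection*{(A2) Stable cohomology} For each $N$ there is an $h_0$ such that, for all $h\geq h_0$ and all $m\geq0$, the map
\begin{equation*}
\Q[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_m]\to H^*(\M_{h,m})
\end{equation*}
is an isomorphism in degrees up to $N$ \cite{H85}, \cite{Lo96}, \cite{MW}. Here $|\kappa_a|=2a$, and $\kappa_a$ is the Miller--Morita--Mumford class of the closed surface. In the same range, fixing a trivialized disc does not change the homology of $B\Diff(\Sigma_h)$. For $m=0$ the degrees $i\leq(2h-2)/3$ are stable \cite{Bo}.

\subsection*{(A3) Unstable cohomology} For $g\geq2$ we have $H^i(\M_g)=0$ for $i>4g-5$ \cite{H86} and for $i=4g-5$ \cite{CFP}, \cite{MSS}. By duality $H_c^k(\M_g)=0$ for $k<2g$, and this also holds for $g=1$.

The group $H^*_c(\M_{1,1};\Sym^k\mathbb{V})$ vanishes for odd $k$, and is $\Q$ in degree $2$ for $k=0$. For even $k>0$ it is concentrated in degree $1$, where it has dimension $2s_{k+2}+1$. This is the Eichler--Shimura theorem.

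\subsection*{(A4) Surfaces} The identity component of $\Diff(\Sigma_g)$ is equivalent to $SO(3)$ for $g=0$, is equivalent to $T^2$ for $g=1$, and is contractible for $g\geq2$ \cite{EE}. For $g\geq2$ the space of essential circle systems in a given isotopy class is contractible \cite{Gr}.

Fix a small $\epsilon>0$. Let $\mathbb{T}_c\subset\mathbb{T}_g$ be the set where the class $c$ has hyperbolic length less than $\epsilon$; for $g=1$ use extremal length. A finite intersection of the $\mathbb{T}_c$ is nonempty exactly when the classes have disjoint representatives, and it is then contractible. The image of $\bigcup_c\mathbb{T}_c$ in $\M_g$ is a collar neighborhood of infinity. Together with $\partial\Mb_g$ it forms a neighborhood $V$ of the boundary such that $H_*(\Mb_g,\partial\Mb_g)\cong H_*(\Mb_g,V)$. See \cite{Iv}.

\subsection*{(A5) Flag complexes} Under the hypotheses of Lemma \ref{lem:room}, the semi-simplicial space with $p$-simplices $Z_{p+1}$ has weakly contractible realization. This is \cite[Theorem 6.2]{GRW} over a point.

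\subsection*{(A6) Hodge theory} Rational chains on complex varieties lift to a symmetric monoidal $\infty$-functor with values in complexes of mixed Hodge structures, which induces Deligne's mixed Hodge structure on homology \cite{CH}.

\begin{thebibliography}{BCGP}

\bibitem[Bo]{Bo} S. Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. 270 (2012).

\bibitem[BCGP]{BCGP} F. Brown, M. Chan, S. Galatius and S. Payne, \emph{Hopf algebras in the cohomology of $\A_g$, $\mathrm{GL}_n(\Z)$, and $\SL_n(\Z)$}, preprint (2024).

\bibitem[CGP]{CGP} M. Chan, S. Galatius and S. Payne, \emph{Tropical curves, graph complexes, and top weight cohomology of $\M_g$}, J. Amer. Math. Soc. 34 (2021).

\bibitem[ChL1]{ChL} R. Charney and R. Lee, \emph{Cohomology of the Satake compactification}, Topology 22 (1983).

\bibitem[ChL2]{ChL2} R. Charney and R. Lee, \emph{Moduli space of stable curves from a homotopy viewpoint}, J. Differential Geom. 20 (1984).

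\bibitem[CL]{CL} J. Chen and E. Looijenga, \emph{The stable cohomology of the Satake compactification of $\A_g$}, Geom. Topol. 21 (2017).

\bibitem[CFP]{CFP} T. Church, B. Farb and A. Putman, \emph{The rational cohomology of the mapping class group vanishes in its virtual cohomological dimension}, Int. Math. Res. Not. (2012).

\bibitem[CH]{CH} J. Cirici and G. Horel, \emph{Mixed Hodge structures and formality of symmetric monoidal functors}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[DW]{DW} V. Dolgushev and T. Willwacher, \emph{Operadic twisting -- with an application to Deligne's conjecture}, J. Pure Appl. Algebra 219 (2015).

\bibitem[EE]{EE} C. Earle and J. Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. 3 (1969).

\bibitem[GKRW]{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. 212 (2014).

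\bibitem[GK]{GK} E. Getzler and M. Kapranov, \emph{Modular operads}, Compositio Math. 110 (1998).

\bibitem[Gr]{Gr} A. Gramain, \emph{Le type d'homotopie du groupe des diff\'eomorphismes d'une surface compacte}, Ann. Sci. \'Ec. Norm. Sup\'er. 6 (1973).

\bibitem[Ha]{Ha} R. Hain, \emph{The rational cohomology ring of the moduli space of abelian 3-folds}, Math. Res. Lett. 9 (2002).

\bibitem[H85]{H85} J. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

\bibitem[H86]{H86} J. Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem[Ho]{Ho} W. Hoyt, \emph{On products and algebraic families of Jacobian varieties}, Ann. of Math. 77 (1963).

\bibitem[Iv]{Iv} N. Ivanov, \emph{Mapping class groups}, in Handbook of Geometric Topology, North-Holland, 2002.

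\bibitem[KWZ]{KWZ} A. Khoroshkin, T. Willwacher and M. \v{Z}ivkovi\'c, \emph{Differentials on graph complexes}, Adv. Math. 307 (2017).

\bibitem[KSV]{KSV} T. Kimura, J. Stasheff and A. Voronov, \emph{On operad structures of moduli spaces and string theory}, Comm. Math. Phys. 171 (1995).

\bibitem[Lo93]{Lo93} E. Looijenga, \emph{Cohomology of $\M_3$ and $\M_3^1$}, Contemp. Math. 150 (1993).

\bibitem[Lo96]{Lo96} E. Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. 5 (1996).

\bibitem[MW]{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[McS]{McS} D. McDuff and G. Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. 31 (1976).

\bibitem[Me]{Me} S. Merkulov, \emph{Gravity prop and moduli spaces $\M_{g,n}$}, preprint (2021).

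\bibitem[MeW]{MeW} S. Merkulov and T. Willwacher, \emph{Props of ribbon graphs, involutive Lie bialgebras and moduli spaces of curves}, preprint (2015).

\bibitem[MSS]{MSS} S. Morita, T. Sakasai and M. Suzuki, \emph{Abelianizations of derivation Lie algebras of the free associative algebra and the free Lie algebra}, Duke Math. J. 162 (2013).

\bibitem[Na]{Na} Y. Namikawa, \emph{On the canonical holomorphic map from the moduli space of stable curves to the Igusa monoidal transform}, Nagoya Math. J. 52 (1973).

\bibitem[PW]{PW} S. Payne and T. Willwacher, \emph{Weight 11 compactly supported cohomology of moduli spaces of curves}, Int. Math. Res. Not. (2024).

\bibitem[St]{St} J. Steinebrunner, \emph{The surface category and tropical curves}, preprint (2021).

\bibitem[To]{To} O. Tommasi, \emph{Rational cohomology of the moduli space of genus 4 curves}, Compositio Math. 141 (2005).

\bibitem[Wa]{Ward} B. Ward, \emph{Maurer--Cartan elements and cyclic operads}, arXiv:1409.5709.

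\end{thebibliography}

\end{document}
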